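# THE ORDER OF A NORMAL MIXTURE: LIMIT LAW OF THE LIKELIHOOD RATIO

Claude

*Autonomous unpublished manuscript*

The likelihood ratio is the natural statistic for choosing the number of components in a normal mixture. With unrestricted means, its null limit has been available only for two components with known variance. We find the limit for testing any order $m_0$ against any larger order $m_0+k$ when all weights, means and variances are unknown. The parameter space is not compact and the fitted weights are unrestricted. Unequal variances require only a floor or a penalty, without which the statistic is infinite. After subtracting $kb_n$, the statistic converges to the sum of the $k$ largest points of a Poisson process. Here $b_n=\log\log n-\log(2\pi^2)$ for a common variance, and $b_n$ is $\log\log n+\log\log\log n$ plus an explicit constant for unequal variances. The resulting test has asymptotically exact size uniformly over compact null sets in which components may merge. We also show that an overfitted maximum likelihood estimator recovers the true components efficiently.

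**1. Introduction.** A geneticist looking for a major gene and a clinician looking for subtypes of a disease both ask how many normal components their data contain. Let $f(x;\theta,\sigma)$ be the $N(\theta,\sigma^2)$ density. For a random sample $X_1,\ldots,X_n$, consider the model

$$
g(x)=\sum_{j=1}^m\alpha_jf(x;\theta_j,\sigma_j),\qquad \alpha_j\ge0,\quad \sum_{j=1}^m\alpha_j=1, \tag{1.1}
$$

with log-likelihood $l_n(g)=\sum_i\log g(X_i)$. The *order* of a mixture is the number of its distinct components with positive weight.

The null distribution of the likelihood ratio test (LRT) for the order has been sought since Wolfe (1971). Simulations have suggested several different chi-squared laws [McLachlan (1987)], and Feng and McCulloch (1994) found that the answer changes with the lower bound placed on the variances. Chen and Li (2009) point out that no theory was available to decide among these recommendations. The following example shows the obstacles.

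EXAMPLE 1. Let the data be $N(0,1)$, and add a component $f(x;\theta,\sigma)$ with a small weight. The score for this weight is $f(x;\theta,\sigma)/f(x;0,1)-1$.

1. *Too many directions.* Scores with distant means are nearly uncorrelated. The LRT statistic therefore diverges, even when $\sigma=1$ is known [Hartigan (1985)].
2. *Degenerate variances.* The score has infinite variance when $\sigma^2\ge2$, and the likelihood is unbounded as $\sigma\to0$.
3. *Cancellation.* Since $\partial^2f/\partial\theta^2=2\,\partial f/\partial(\sigma^2)$, components close to $N(0,1)$ can cancel one another, to an order that grows with their number.

Most existing theory removes some of these obstacles by assumption. Dacunha-Castelle and Gassiat (1999), Liu and Shao (2003), Azaïs, Gassiat and Mercadier (2009) and Le et al. (2026) work on compact parameter spaces, under conditions that exclude unequal unknown variances. Chen and Chen (2003) treat two components with a common unknown variance and bounded means. Kasahara and Shimotsu (2015, 2019) allow unequal variances, for one extra component whose weight is kept away from zero. Another approach changes the statistic. This gives the EM-test [Chen and Li (2009), Chen, Li and Fu (2012)] and the split LRT [Wasserman, Ramdas and Balakrishnan (2020), Shi and Drton (2024)].

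The closest work concerns Hartigan's model $(1-\alpha)N(0,1)+\alpha N(\theta,1)$ with $\theta\in\mathbb R$. Bickel and Chernoff (1993) found the limit of the maximal score. Liu and Shao (2004) proved that the LRT statistic minus $\log\log n-\log(2\pi^2)$ has limiting distribution function $\exp(-e^{-x/2})$. Hall and Stewart (2005) and Azaïs, Gassiat and Mercadier (2006) studied the power. These results meet the first obstacle, for two components of known variance.

In this paper we meet all three obstacles, for arbitrary null and alternative orders. Section 2 gives the limit for a common unknown variance and Section 3 for unequal variances. Section 4 contains applications to testing, estimation and order selection. Complete proofs are in the Appendix.

**2. Mixtures with a common unknown variance.** Let $l_n^{(m)}$ be the supremum of $l_n$ over (1.1) with $\sigma_1=\cdots=\sigma_m$, with no other restriction. Define

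$$
LR_n(m_0,m)=2\{l_n^{(m)}-l_n^{(m_0)}\},\qquad b_n=\log\log n-\log(2\pi^2).
$$

For independent standard exponential variables $E_1,E_2,\ldots$, put

$$
\xi_j=-2\log(E_1+\cdots+E_j),\qquad \Xi_k=\xi_1+\cdots+\xi_k.
$$

Thus $\xi_1>\xi_2>\cdots$ are the points of a Poisson process with, on average, $e^{-x/2}$ points above $x$.

THEOREM 1. *Suppose the true distribution is a normal mixture of order $m_0$ with a common variance. For every $k\ge1$,*

$$
\bigl(LR_n(m_0+j-1,m_0+j)-b_n\bigr)_{j=1}^k\xrightarrow{d}(\xi_1,\ldots,\xi_k). \tag{2.1}
$$

*In particular, $LR_n(m_0,m_0+k)-kb_n\xrightarrow{d}\Xi_k$.*

Neither the centering nor the limit depends on $m_0$ or on the true parameters. An informal explanation is as follows. In Example 1 with $\sigma=1$, the function $f^2(x;\theta,1)/f(x;0,1)$ is a multiple of $f(x;2\theta,1)$. A new component therefore acts as a window that looks for an excess of observations near $2\theta$. The sample extends to about $\pm(2\log n)^{1/2}$, so the number of nearly independent windows is of order $(\log n)^{1/2}$. Each surplus component takes the best window still available and gains about $\log\log n$. Splitting a true component gains much less.

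**3. Mixtures with unequal variances.**

3.1. *The statistic.* Let $s_n^2$ be the sample variance, and define

$$
pl_n(g)=l_n(g)+\sum_{j=1}^mp(\sigma_j/s_n).
$$

In this model, $l_n^{(m)}$ denotes the supremum of $pl_n$ over all of (1.1), and $LR_n$ is defined from it as before. Let $\sigma_{01},\ldots,\sigma_{0m_0}$ be the true component standard deviations, and $\mathrm{sd}(X)$ the population standard deviation. We use the following conditions:

C1. For some $\varepsilon\ge0$, $p=-\infty$ on $(0,\varepsilon)$. On the rest of $(0,\infty)$, $p$ is finite, continuous and nonpositive.

C2. For some $\gamma>0$, $p(\sigma)\le-\sigma^{-\gamma}$ for all small $\sigma$.

C3. $\min_r\sigma_{0r}>\varepsilon\,\mathrm{sd}(X)$.

Taking $p=0$ on $[\varepsilon,\infty)$ with $\varepsilon>0$ gives the ordinary LRT with the floor $\sigma_j\ge\varepsilon s_n$. Taking $p(\sigma)=-a(\sigma^{-2}+\log\sigma^2)$ with fixed $a>0$ gives the variance penalty of Chen and Li (2009); see also Chen, Tan and Zhang (2008). In that case $\varepsilon=0$ and no parameter is constrained.

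3.2. *Asymptotic properties.* Put $\kappa=\max_r\sigma_{0r}/\mathrm{sd}(X)$ and

$$
J(\kappa)=\int_0^\infty\exp\Bigl\{p\Bigl(\kappa\sqrt{2/(1+y^2)}\Bigr)\Bigr\}\,dy .
$$

The centering is now

$$
b_n=\log\log n+\log\log\log n+\log\{J(\kappa)^2/(8\pi^3)\}. \tag{3.1}
$$

THEOREM 2. *Suppose C1–C3 hold and the true distribution is a normal mixture of order $m_0$. Then (2.1) holds for every $k\ge1$, with $b_n$ given by (3.1). In particular,*

$$
LR_n(m_0,m_0+k)-kb_n\xrightarrow{d}\Xi_k .
$$

For the floor, $J(\kappa)^2=2\kappa^2/\varepsilon^2-1$. For the test of homogeneity, $\kappa=1$. The classical statistic for one normal against two, with $0<\varepsilon<1$, thus satisfies

$$
\Pr\Bigl\{LR_n(1,2)\le\log\log n+\log\log\log n+\log\frac{2\varepsilon^{-2}-1}{8\pi^3}+x\Bigr\}\to\exp(-e^{-x/2}).
$$

No chi-squared law is asymptotically correct. Lowering the floor shifts the limit by about $2\log(1/\varepsilon)$, which agrees in direction with the findings of Feng and McCulloch (1994).

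The windows of Section 2 also explain (3.1). In Example 1 with $\sigma^2<2$, the window has width $s$, where $s^{-2}=2\sigma^{-2}-1$. The search now runs over both position and width, and the second dimension produces the term $\log\log\log n$. The number of windows is proportional to $\int s^{-2}\,ds$ weighted by the penalty, which is $J$. Components with infinite Fisher information can only examine the edge of the sample. They are too few to affect the limit.

**4. Applications.** The results of this section hold in both models. For unequal variances we assume C1–C3. An *almost maximizer* of order $m$ is a mixture (1.1) whose criterion is within $1/n$ of $l_n^{(m)}$.

4.1. *A test with uniformly correct size.* Let $m=m_0+k$. For a common variance put $\hat b_n=b_n$. For unequal variances, take an almost maximizer of order $m$, and let $\hat\sigma$ be the largest standard deviation among its components of weight at least $n^{-1/4}$. Define $\hat b_n$ by (3.1) with $\hat\sigma/s_n$ in place of $\kappa$. Let $q_\beta$ be the upper $\beta$ quantile of $\Xi_k$.

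THEOREM 3. *Let $\mathcal N$ be a compact set of parameter vectors of $m_0$-component mixtures with positive weights. Components may coincide, but suppose that some point of $\mathcal N$ has order $m_0$. Then*

$$
\sup_{\mathcal N}\Pr\{LR_n(m_0,m)>k\hat b_n+q_\beta\}\to\beta .
$$

*At every fixed mixture whose order lies in $(m_0,m]$, the rejection probability tends to one.*

The calibration is therefore valid when null components merge at any rate. The limits for the EM-test cited above concern a fixed null of order exactly $m_0$.

4.2. *Estimation with too many components.*

THEOREM 4. *Suppose the true order is $m_0$, and take an almost maximizer of order $m_0+k$. Its components can be labeled so that the last $k$ have total weight $o_p(n^{-1/2})$, and the parameter vector $\hat\vartheta$ of the first $m_0$ satisfies*

$$
\sqrt n(\hat\vartheta-\vartheta_0)\xrightarrow{d}N(0,\mathcal I^{-1}).
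$$

*Here $\mathcal I$ is the Fisher information of the $m_0$-component model.*

When the fitted weights are kept away from zero, the known rates for unequal variances are $n^{-1/8}$ for one surplus component and slower for more [Ho and Nguyen (2016), Zhang and Zhang (2026)]. Theorem 4 shows that the unrestricted estimator loses nothing at a fixed true mixture. The statement is pointwise and does not conflict with minimax lower bounds.

4.3. *Order selection.* Let $\hat m$ maximize $2l_n^{(m)}-mc_n$ over $m\le\bar m$, where $\bar m$ exceeds the true order $m_0$.

COROLLARY 1. *Suppose $0\le c_n=O(\log\log n)$ and $c_n-b_n\to x\in[-\infty,\infty]$. Then $\hat m-m_0\xrightarrow{d}\min(\Pi,\bar m-m_0)$, where $\Pi$ is Poisson with mean $e^{-x/2}$.*

Thus $b_n$ is the exact threshold for consistency. In particular, AIC selects $\bar m$ with probability tending to one.

These results are asymptotic, and we have not studied their numerical accuracy. Since $\log\log n<3$ for $n\le10^8$, convergence is likely to be slow, and we do not suggest replacing the EM-test in small samples. Local power, uniformity over vanishing null weights, and multivariate data are not treated.

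## APPENDIX: PROOFS

We first show that components other than the windows described above gain $o(\log\log n)$. We then approximate the windows by a Gaussian field and find its extremes.

Several ingredients come from earlier work. The use of a strong approximation follows Bickel and Chernoff (1993), and the field is that of Siegmund and Worsley (1995). The concavity argument in Lemma 3 is standard [van de Geer (2000)]. Lemma 1 is in the spirit of Gassiat and van Handel (2014), and analytic geometry was brought to singular models by Watanabe (2009).

**A.1. Setting.** To obtain uniformity, we let the true density $g_0=\sum_{r=1}^{m_0}w_rf_r$, with $f_r=f(\cdot;\theta_{0r},\sigma_{0r})$, depend on $n$. Its parameters converge to a limit that has positive weights and satisfies C3. Components may coincide, and $b_n$ is computed from the limit. By scale invariance we take $\max_r\sigma_{0r}=1$.

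Write $p_n(\sigma)=p(\sigma/s_n)$. In the common variance model, put $p_n=0$ and $\gamma=1$, and let all mixtures have a common variance. Define

$$
L=(2\log n)^{1/2},\quad \lambda=\lceil\log L\rceil,\quad R=\lambda^3,\quad \tau_n=\lambda^{-12/\gamma},\quad \delta_n=\lambda/\sqrt n .
$$

Note that $b_n\sim2\lambda$. We write $a\lesssim b$ for $a\le Cb$, and $a\preceq b$ for $a\le\lambda^Cb$. A quantity is *negligible* if it is $O(L^{-a})$ for every $a$; an example is $e^{-c\lambda^2}$. We abbreviate "with probability tending to one" to w.h.p. The true and empirical measures are $P$ and $P_n$.

Direct calculation gives

$$
\log g_0(x)=-x^2/2+O(1+|x|),\qquad |(\log g_0)'(x)|\lesssim1+|x|, \tag{A.1}
$$

and $\operatorname{sign}(x)(\log g_0)'(x)\le C-|x|$. Hence $\mathcal X=\{x:ng_0(x)\ge L/\lambda\}$ is an interval with endpoints $\pm L+O(1)$, $nP(\mathcal X^c)\lesssim1/\lambda$, and

$$
ng_0(x)\ge(L/\lambda)\exp[cL\min\{1,\operatorname{dist}(x,\mathcal X^c)\}],\qquad x\in\mathcal X. \tag{A.2}
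$$

We work on the event that all observations lie in $\mathcal X$, which holds w.h.p.

From now on a mixture may have any total mass. Put

$$
\Lambda(h)=\sum_i\log\{1+h(X_i)\}-nPh,\qquad D(h)=P\{h-\log(1+h)\},
$$

$$
h_g=g/g_0-1,\qquad V(g)=\Lambda(h_g)+\sum_jp_n(\sigma_j).
$$

Then $\Lambda$ is concave, $D$ is convex, and both vanish at $0$. Normalizing $g$ to mass one does not decrease $V(g)$. The supremum of $V$ over $m$-component mixtures is therefore $V_m=l_n^{(m)}-l_n(g_0)$.

Every function class below is contained in a family built from boundedly many real parameters by algebraic operations, $\exp$, $\log$ and indicators of intervals. Such families are VC-subgraph with bounded index [Wilkie (1996), Laskowski (1992)]. We use Corollary 5.1 of Chernozhukov, Chetverikov and Kato (2014) in the following form. If $nP\phi^2\le v^2$ throughout the class, and its envelope satisfies $F\le b$ and $nPF^2\le K^2v^2$ with $K\ge2$, then

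$$
E\sup_\phi|n(P_n-P)\phi|\lesssim v(\log K)^{1/2}+b\log K. \tag{A.3}
$$

**A.2. Remote and near components.** Consider the polynomials $q=\log(w_{r'}f_{r'}/w_rf_r)$ and their derivatives, omitting those that vanish identically. Let $\mathcal S$ consist of their zeros in $\mathcal X$, the endpoints of $\mathcal X$, and $0$. It has boundedly many points, which cut $\mathcal X$ into intervals called *pieces*. Put $\Delta(x)=\operatorname{dist}(x,\mathcal S)$.

For each piece $I$, fix an index $r$ for which $w_rf_r$ is largest on $I$, and put $\rho_I=(w_rf_r/g_0)^{1/2}$. Then

$$
\rho_I\le1\ \text{ on }\mathbb R,\qquad \rho_I\ge m_0^{-1/2}\ \text{ and }\ |\rho_I'|\lesssim1/\Delta\ \text{ on }I. \tag{A.4}
$$

To see the last bound, write $\rho_I^{-2}=\sum_{r'}e^q$. On $I$, $q\le0$ and $q'$ is affine with constant sign. Moving a distance $\Delta(x)$ in the direction in which $q$ increases shows that $q(x)\le-|q'(x)|\Delta(x)/2$. Hence $|q'|e^q\le1/\Delta$.

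For a component $f(\cdot;\theta,\sigma)$ and a piece $I$, write $f^2(\cdot;\theta,\sigma)/f_r=e^Q$. Then $Q$ is a polynomial with $Q''=\sigma_{0r}^{-2}-2\sigma^{-2}$. If $Q''<0$, then $e^Q$ is a multiple of a density $f(\cdot;z,s)$, with $s^{-2}=-Q''$. We call the component *remote* if, for some piece $I$, this holds with $z\in I$ and $\Delta(z)\ge R(1+s)$. Let

$$
\mathcal B=\{\omega=(z,s):z\in\mathcal X,\ \Delta(z)\ge R(1+s),\ s\ge\tau_n/2\}.
$$

Each $\omega\in\mathcal B$ determines one remote component, and every remote component with $\sigma\ge\tau_n$ arises in this way. Since $|z|\ge R$, (A.1) forces $\sigma_{0r}=1+O(1/R)$ on the piece containing $z$. The standard deviation of the component is therefore

$$
\sigma(\omega)=\{2s^2/(1+s^2)\}^{1/2}\{1+O(1/R)\}. \tag{A.5}
$$

The next lemma controls cancellation of every order.

LEMMA 1. *Let $A$ be a finite union of compact rectangles in $\Theta=\mathbb R\times(0,\infty)$ on which $\sigma^2\le1.1$. Let $A'$ be closed in $\Theta$ and disjoint from $A$. Suppose $N$ is a linear combination of at most $m+m_0$ normal densities with parameters in $A$, and $B$ is a nonnegative combination of at most $m$ with parameters in $A'$. Then*

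$$
|N(x)|\le C\|N+B\|_1e^{-0.45x^2},
$$

*where $C$ depends only on $A,A',m,m_0$.*

PROOF. Let $\|N\|_*$ be the Sobolev $H^1$ norm of $N(x)e^{0.45x^2}$. It dominates the supremum of that function.

First fix a finite set $A_0$ disjoint from $A$, and let $B$ be any linear combination with parameters in $A_0$. We claim that

$$
\|N\|_*\lesssim\|N+B\|_2. \tag{A.6}
$$

By homogeneity, the coefficients may be confined to $[-1,1]$. Both squared norms are then real analytic functions of coefficients and parameters that range over a compact semianalytic set.

The curve selection lemma states that each point in the closure of a semianalytic set is the starting point of an analytic arc that enters the set [Łojasiewicz (1965)]. If (A.6) fails, it gives an analytic arc $(N_t,B_t,\eta_t)$ with $\eta_0=0$ and

$$
\|N_t+B_t\|_2^2<\eta_t\|N_t\|_*^2\qquad\text{for small }t>0.
$$

In the norm $\|\cdot\|_*$, expand $N_t=t^dN^{(d)}+O(t^{d+1})$ with $N^{(d)}\ne0$. The coefficient $N^{(d)}$ is a finite sum of polynomial multiples of normal densities with parameters in $A$. Nonzero polynomial multiples of distinct normal densities are linearly independent. Hence the coefficient of $t^d$ in $N_t+B_t$ is nonzero, and $\|N_t+B_t\|_2\gtrsim t^d\gtrsim\|N_t\|_*$. This contradicts $\eta_t\to0$ and proves (A.6).

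By (A.6) with $A_0$ empty, it remains to show that $\|N\|_2\lesssim\|N+B\|_1$ in the setting of the lemma. Suppose instead that $\|N_\nu\|_2=1$ and $\|N_\nu+B_\nu\|_1\to0$. The $N_\nu$ are bounded in $\|\cdot\|_*$, so a subsequence converges in $L^1$ and $L^2$, say to $-B$. Then $B_\nu\to B$ in $L^1$, so the $B_\nu$ are tight and uniformly integrable.

As the $B_\nu$ are nonnegative combinations, any component whose parameters leave all compact subsets of $\Theta$ has weight tending to zero. Thus $B$ is a combination of densities with parameters in a finite set $A_0\subset A'$. Now $\|N_\nu+B\|_2\to0$ contradicts (A.6). $\square$

Fix a small $\eta>0$. Let $U_i$ be the set of parameters within distance $i\eta$, in the maximum norm, of the limiting true components. For a mixture $g$ with at most $m$ components, one of the shells $U_{i+1}\setminus U_i$, $1\le i\le m+1$, contains no component. Take the first such $i$, and call the components in $U_i$ *near*. For large $n$ no remote component is near, because $z$ is bounded when $(\theta,\sigma)\in U_{m+2}$ and $\sigma_{0r}$ is close to one.

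Let $\mathcal H(\tau)$ be the class of functions $h=th_g$, where $0\le t\le1/2$ and $g$ has at most $m$ components, all with $\sigma_j\ge\tau$. Then $h\ge-1/2$. Write

$$
h=h_0+\sum_jh_j,\qquad h_j=t\alpha_jf(\cdot;\theta_j,\sigma_j)/g_0,\qquad u_j=\min(h_j^2,h_j)\,g_0,
$$

where $j$ runs over the components that are not near.

LEMMA 2. *Let $h\in\mathcal H(\tau)$, with $\tau\le1$ and $D(h)\le\delta^2\le1$. Then:*

(a) *$|h_0|\lesssim\delta g_0^{-1/8}$, $P|h|+\sum_jPh_j\lesssim\delta$ and $\int u_j\lesssim\delta^2$;*

(b) *$u_j(x)\lesssim\delta^2(1+|x|)/\tau$;*

(c) *if $\tau=\tau_n$, $\delta\le\delta_n$ and component $j$ is not remote, then $u_j\preceq\delta^2/(\Delta+1/L)$ on $\mathcal X$.*

PROOF. (a) For $h\ge-1/2$, $h-\log(1+h)$ is comparable to $\min(h^2,|h|)$. Hence $P|h|\lesssim\delta$. Apply Lemma 1 with $N=h_0g_0$ and $B=\sum_jh_jg_0$. With (A.1), this bounds $h_0$. The other bounds follow from $h_j\le|h|+|h_0|$.

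(b) Take the interval of length $\tau/(1+|x|)$ that starts at $x$ and points toward $\theta_j$. On it, $f(\cdot;\theta_j,\sigma_j)$ is at least a constant times its value at $x$, and $g_0$ varies by a bounded factor. So $u_j\gtrsim u_j(x)$ there. Integrate and use (a).

(c) Write $\Delta=\Delta(x)$. If $\Delta\le\lambda^2/L$, use (b). Otherwise, (b) and (A.2) show that $h_j<1$ on $I'=[x-\Delta/2,x+\Delta/2]$. By (A.4), $u_j$ is then comparable on $I'$ to a constant multiple of $e^Q$. By (a), it suffices to find an interval in $I'$ of length $\ell$, with $\Delta\preceq\ell$, on which $Q\ge Q(x)-1$. Start at $x$ and move in a direction in which the derivative of $Q$ is nonnegative.

If $\Delta\le4R$, take $\ell=\min(\Delta/2,\tau_n)$, using $Q''\ge-2/\tau_n^2$. If $\Delta>4R$ and $Q''\ge-(4R/\Delta)^2$, take $\ell=\Delta/(4R)$.

In the remaining case, $\Delta>4R$ and $s<\Delta/(4R)$. If $|z-x|\le\Delta/2$, then $z$ lies in the same piece and $\Delta(z)\ge\Delta/2\ge R(1+s)$. The component would then be remote. Hence $|z-x|>\Delta/2$, and $Q$ increases along an interval of length $\ell=\Delta/2$. $\square$

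LEMMA 3. *The following hold w.h.p.*

(a) *Every $m$-component mixture $g$ of mass one with $V(g)\ge-\lambda^2$ has $\min_j\sigma_j\ge\tau_n$ and $D(h_g/2)\le\delta_n^2$.*

(b) *If $g$ has at most $m$ components, none of them remote, and $\min_j\sigma_j\ge\tau_n$, then $\Lambda(h_g)\le\lambda^{1/2}$.*

PROOF. Let $\mathcal C\subset\mathcal H(\tau)$ be closed under multiplication by numbers in $[0,1]$. For $1\le v\le\sqrt n$, put $\delta=v/\sqrt n$, $\phi_h=1_{\mathcal X}\log(1+h)$ and

$$
G=\sup\{n(P_n-P)\phi_h:h\in\mathcal C,\ D(h)\le\delta^2\}.
$$

Since $h\ge-1/2$ and $nP(\mathcal X^c)\lesssim1/\lambda$,

$$
\Lambda(h)\le n(P_n-P)\phi_h-nD(h)+C/\lambda .
$$

If $G\le v^2/4$, it follows that for all $h\in\mathcal C$,

$$
\Lambda(h)\le v^2/2,\qquad\text{and}\qquad\Lambda(h)<-v^2/2\ \text{ when }D(h)\ge\delta^2. \tag{A.7}
$$

For $D(h)>\delta^2$, we have used $\Lambda(th)\ge t\Lambda(h)$, with $t$ chosen so that $D(th)=\delta^2$.

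To bound $G$, note that $nP\phi_h^2\lesssim nD(h)\le v^2$ and

$$
|\log(1+h)|\lesssim\log(1+|h_0|)+\sum_j\log(1+h_j),\qquad \log^2(1+h_j)\lesssim u_j/g_0.
$$

On $\mathcal X$, Lemma 2 gives $|h_0|\lesssim v$ and $u_j/g_0\lesssim v^2\lambda/\tau$. It also shows that (A.3) applies with $K^2\lesssim L^2/\tau$ and $b\lesssim\log(2+v^2\lambda/\tau)$. Therefore

$$
\Pr(G>v^2/4)\lesssim v^{-1}(\log K)^{1/2}+v^{-2}b\log K. \tag{A.8}
$$

(a) We first exclude small variances in the model of Section 3. Take $\mathcal C=\mathcal H(\tau)$, $\tau=2^{-i}\tau_n$ and $v=\tau^{-\gamma/4}=2^{i\gamma/4}\lambda^3$, for those $i\ge1$ with $v\le\sqrt n$. Both $\log K$ and $b$ are $O(\lambda+i)$, so the bounds (A.8) sum to $o(1)$.

Since $\Lambda(h_g)\le2\Lambda(h_g/2)$, (A.7) and C2 show that w.h.p., whenever $\tau\le\min_j\sigma_j<2\tau$,

$$
V(g)\le\tau^{-\gamma/2}-c\tau^{-\gamma}<-\lambda^2.
$$

For the remaining $i$ we have $\tau^{-\gamma/2}>n$. The trivial bound $\Lambda(h_g)\le n\log(1/\tau)+O_p(n)$ then gives $V(g)<-\lambda^2$ again.

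In the model of Section 2, there is a $c>0$ such that w.h.p. no $m$ intervals of length $2c$ together contain half of the sample. Hence $l_n(g)\le-n\log\sigma-nc^2/(4\sigma^2)$. Since $l_n(g_0)=O_p(n)$, this excludes $\sigma<\tau_n$.

In both models, now take $\mathcal C=\mathcal H(\tau_n)$ and $v=\lambda$. The bound (A.8) tends to zero. As $\Lambda(h_g/2)\ge V(g)/2\ge-\lambda^2/2$, (A.7) gives $D(h_g/2)\le\delta_n^2$.

(b) Let $\mathcal C$ be the part of $\mathcal H(\tau_n)$ without remote components, and take $v^2=\lambda^{1/2}$. Since $\int_{\mathcal X}(\Delta+1/L)^{-1}\lesssim\lambda$, Lemma 2(c) improves the envelope ratio to $K\preceq1$. Thus $\log K$ and $b$ are $O(\log\lambda)$, and (A.8) tends to zero. Apply (A.7) to $h_g/2$. $\square$

**A.3. Gaussian approximation.** For $\omega=(z,s)\in\mathcal B$ with $z$ in the piece $I$, put

$$
e_\omega=f(\cdot;z,s)^{1/2},\qquad\psi_\omega=e_\omega\rho_I/\rho_I(z).
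$$

The remote component determined by $\omega$ is a multiple of $\psi_\omega g_0^{1/2}$. Adding $k\le m$ such components to a mixture $g$ adds to $h_g$ a function

$$
H=(ng_0)^{-1/2}\sum_{j=1}^ka_j\psi_{\omega_j},\qquad a_j\ge0. \tag{A.9}
$$

LEMMA 4. *On a suitable probability space there is a two-sided Brownian motion $W$ such that, with $Z(\omega)=\int e_\omega\,dW$,*

$$
2\Lambda(H)=2\sum_ja_jZ(\omega_j)-\Bigl\|\sum_ja_je_{\omega_j}\Bigr\|_2^2+o_p(1),
$$

*uniformly over (A.9) with $a_j\lesssim\lambda$. Also, uniformly, $PH=o(n^{-1/2})$ and*

$$
\delta_n\sum_ig_0(X_i)^{-1/8}H(X_i)=o_p(1). \tag{A.10}
$$

PROOF. Drop the subscript $\omega$. By (A.4), $\psi\lesssim e$ and $|\psi(x)-e(x)|\lesssim e(x)|x-z|/\Delta(z)$. Hence $\|\psi-e\|_2\lesssim s/\Delta(z)\le1/R$.

Next, $e(x)\lesssim\tau_n^{-1/2}\exp\{-(x-z)^2/(4s^2)\}$, and $z$ is at distance at least $R(1+s)$ from both $0$ and $\mathcal X^c$. Therefore

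$$
\|e1_{\mathcal X^c}\|_2,\qquad\sup_{\mathcal X}e\,(ng_0)^{-1/2},\qquad\sup_{\mathbb R}e\,g_0^{1/8}
$$

are negligible. For the second, use the bound on $e$ within distance one of the endpoints of $\mathcal X$, and (A.2) elsewhere. For the third, use the bound on $e$ when $|x|\le|z|/2$, and (A.1) elsewhere.

It follows that $\int eg_0^{1/2}$ is negligible, which bounds $PH$. The left side of (A.10) is at most a negligible factor times $P_ng_0^{-3/4}=O_p(1)$.

Now write

$$
\Lambda(H)=n(P_n-P)\{1_{\mathcal X}\log(1+H)\}-nP[1_{\mathcal X}\{H-\log(1+H)\}]-nP(1_{\mathcal X^c}H).
$$

The last term is negligible by the Cauchy–Schwarz inequality. As $H$ is negligible on $\mathcal X$, the middle term equals $-\frac12\|\sum_ja_je_{\omega_j}\|_2^2+O(\lambda^2/R)$.

Let $\tilde H$ be (A.9) with $e$ in place of $\psi$. The functions $1_{\mathcal X}\{\log(1+H)-\tilde H\}$ satisfy the conditions of (A.3) with $v\asymp\lambda/R$, $K\preceq L^{1/2}$ and $b$ negligible. We may thus replace $\log(1+H)$ by $\tilde H$ in the first term, with error $O_p(\lambda^{-3/2})$.

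Let $F_n$ and $F_0$ be the empirical and true distribution functions. By Komlós, Major and Tusnády (1975), $W$ can be constructed so that, uniformly in $x$,

$$
n\{F_n(x)-F_0(x)\}=\sqrt n\Bigl\{\int_{-\infty}^xg_0^{1/2}dW-F_0(x)\int g_0^{1/2}dW\Bigr\}+O_p(\log n).
$$

The function $\phi=1_{\mathcal X}e\,(ng_0)^{-1/2}$ has negligible supremum, and its logarithmic derivative on $\mathcal X$ is $\preceq L$. Its total variation is therefore negligible. Integration by parts gives

$$
n(P_n-P)\phi=\int_{\mathcal X}e\,dW-\int_{\mathcal X}eg_0^{1/2}\,dx\int g_0^{1/2}dW
$$

up to a negligible error. The last term is negligible. So is $\int_{\mathcal X^c}e\,dW$, by integration by parts and $\sup_x|W(x)|/(1+|x|)=O_p(1)$. $\square$

**A.4. Extremes of the Gaussian field.** Put $T_0=0$ and

$$
T_k=\sup\Bigl\{2\sum_{j=1}^ka_jZ(\omega_j)-\Bigl\|\sum_{j=1}^ka_je_{\omega_j}\Bigr\|_2^2+2\sum_{j=1}^kp_n(\sigma(\omega_j))\Bigr\}.
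$$

The supremum is over $a_j\ge0$ and $\omega_j\in\mathcal B$. In the common variance model it is instead over $a_j\ge0$ and $\omega_j=(z_j,1)$, with $z_j\in\mathcal X$ and $\Delta(z_j)\ge R$.

Since $\langle e_\omega,e_{\omega'}\rangle\ge0$, the supremum may be restricted to $a_j\le Z(\omega_j)_+$. For the same reason, the expression in braces is at most $kb_n+\sum_jY(\omega_j)$, where

$$
Y(\omega)=Z(\omega)_+^2+2p_n(\sigma(\omega))-b_n.
$$

LEMMA 5. *We have $\sup_{\mathcal B}Z_+^2\le2\lambda+o_p(\lambda)$ and*

$$
(T_j-T_{j-1}-b_n)_{j=1}^k\xrightarrow{d}(\xi_1,\ldots,\xi_k).
$$

*Requiring $\Delta(z_j)\ge3R$ changes $T_k$ by $o_p(1)$.*

PROOF. The field $Z$ is smooth and has unit variance and correlation

$$
\Bigl(\frac{2ss'}{s^2+s'^2}\Bigr)^{1/2}\exp\Bigl\{-\frac{(z-z')^2}{4(s^2+s'^2)}\Bigr\}.
$$

Its law is invariant under $(z,s)\mapsto(cz+z_0,cs)$, and it induces the metric $(dz^2+2\,ds^2)/(4s^2)$. For a fixed compact rectangle $A$ in the upper half-plane, as $u\to\infty$,

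$$
\Pr\Bigl(\sup_AZ>u\Bigr)\sim\frac{ue^{-u^2/2}}{(2\pi)^{3/2}}\iint_A\frac{dz\,ds}{2\sqrt2\,s^2}. \tag{A.11}
$$

See Siegmund and Worsley (1995), or Chapter 14 of Adler and Taylor (2007). We also use Borell's inequality: a centered Gaussian field with variance at most $v^2$ and expected supremum at most $C$ exceeds $u>C$ with probability at most $\exp\{-(u-C)^2/(2v^2)\}$.

We first treat unequal variances, where (3.1) gives $Lb_n^{1/2}e^{-b_n/2}\to4\pi^{3/2}/J$.

*Step 1: bounded widths.* The part of $\mathcal B$ with $2^i\le s\le2^{i+1}$ is covered by $O(2^{-i}L)$ images of $[0,1]\times[1,2]$ under the invariance maps. The total number is $\preceq L$, so (A.11) proves the first assertion.

By C2 and (A.5), w.h.p. $p_n\le-d_i$ on all these parts. Here $d_i=c2^{-\gamma i}$ for sufficiently negative $i$, and $d_i=0$ otherwise. For fixed $x$, (A.11) bounds the probability that $Z_+^2-2d_i>b_n+x$ somewhere on the $i$th part by $C_x2^{-i}e^{-d_i/2}$. These bounds are summable over all integers $i$.

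Hence $Y\le x$ outside a strip $s_-\le s\le s_+$, except on an event whose limiting probability is arbitrarily small when the strip is wide. Together with (A.11) inside the strip, this also gives $\sup_{\mathcal B}Y\le O_p(1)$.

*Step 2: blocks.* Fix $s_\pm$. The *blocks* are those rectangles

$$
[i\lambda^2+\lambda,(i+1)\lambda^2-\lambda]\times[s_-,s_+]
$$

on which $z\in\mathcal X$ and $\Delta(z)\ge3R(1+s_+)$. Their number is $N_n\sim2L/\lambda^2$. The other values of $z$ are covered by $o(L)$ unit intervals, and over these $Y\le x$ in the strip w.h.p.

On the $i$th block, restrict the integral defining $Z$ to $[i\lambda^2,(i+1)\lambda^2]$. Integration by parts shows that the change is negligible, outside an event of negligible probability. The modified fields are independent and identically distributed.

Let $\bar p(s)$ be a step function with values in $[-\infty,0]$. We claim that

$$
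N_n\Pr\Bigl\{\sup_{\text{block}}(Z_+^2+2\bar p)>b_n+x\Bigr\}\to\frac{e^{-x/2}}J\int_{s_-}^{s_+}e^{\bar p(s)}\frac{ds}{s^2}. \tag{A.12}
$$

Cut the block into columns of unit length in $z$, and each column into boxes on which $\bar p$ is constant. Summing (A.11) over the boxes gives the right side of (A.12). By Bonferroni's inequality, it remains to bound the joint exceedances. All finite levels $u$ involved satisfy $u^2=b_n+O(1)$.

Two boxes in the same or adjacent columns lie in two rectangles that share a side and whose union is a rectangle. Applying (A.11) to these three rectangles shows that the joint probability is $o(ue^{-u^2/2})$. There are $O(\lambda^2)$ such pairs. For each of the other $O(\lambda^4)$ pairs, the correlation is at most some $c<1$. Borell's inequality for $Z(\omega)+Z(\omega')$ then gives the bound $\exp\{-u^2/(1+c)+O(u)\}$. This proves (A.12).

By C1, (A.5) and $s_n\to1/\kappa$ in probability, $p_n(\sigma(\omega))$ lies w.h.p. between two nonrandom step functions. Their integrals in (A.12) can be made arbitrarily close to

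$$
\int_{s_-}^{s_+}\exp\Bigl\{p\Bigl(\kappa\sqrt{2s^2/(1+s^2)}\Bigr)\Bigr\}\frac{ds}{s^2}.
$$

Over $(0,\infty)$ this integral equals $J$, by the substitution $y=1/s$.

Let $Y_{(1)}\ge\cdots\ge Y_{(k)}$ be the largest block maxima of $Y$. The Poisson limit for independent rare events now shows that they converge jointly to $(\xi_1,\ldots,\xi_k)$, when first $n\to\infty$ and then $s_-\to0$, $s_+\to\infty$.

*Step 3: one component per block.* Choose nearly maximizing points in the best $k$ blocks, with $a_j=Z(\omega_j)$. Inner products between different blocks are negligible, so

$$
T_k\ge kb_n+\sum_{j\le k}Y_{(j)}-o_p(1). \tag{A.13}
$$

Conversely, consider a configuration that nearly attains $T_k$. By (A.13) and $\sup Y\le O_p(1)$, each of its points has $Y(\omega_j)\ge-O_p(1)$. With arbitrarily high probability, all these points therefore lie in blocks if the strip is wide enough. Suppose two of them, $\omega$ and $\omega'$, lie in the same block.

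If their correlation is at most $1/2$, then $Z(\omega)+Z(\omega')$ has variance at most $3$ and exceeds $2b_n^{1/2}-1$. For a given pair of columns, Borell's inequality bounds the probability that such points exist by $L^{-4/3+o(1)}$. There are $O(L\lambda^2)$ pairs of columns, so w.h.p. this case does not occur.

If their correlation exceeds $1/2$, put $\bar Z=\sup_{\mathcal B}Z_+$. Together they contribute at most

$$
2(a+a')\bar Z-(a^2+a'^2+aa')\le\tfrac43\bar Z^2.
$$

Then $T_k\le2(k-\frac23)\lambda+o_p(\lambda)$, which contradicts (A.13).

The points thus lie in different blocks, and (A.13) is an equality up to $o_p(1)$. This proves the limit. The last assertion holds because $\Delta\ge3R$ on the blocks.

For a common variance, Step 1 is needed only for the first assertion. In Steps 2 and 3, take $s_-=s_+=1$ and replace (A.11) by Rice's asymptotic formula

$$
\Pr\Bigl\{\sup_{0\le z\le t}Z(z,1)>u\Bigr\}\sim\frac t{4\pi}e^{-u^2/2}.
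$$

Since $2Le^{-b_n/2}/(4\pi)=1$, the limit in (A.12) becomes $e^{-x/2}$. The rest is unchanged. $\square$

**A.5. Proofs of the main results.** By Lemmas 2(a) and 3(a), w.h.p. every mixture of mass one with $V(g)\ge-\lambda^2$ has the following properties:

(i) its components that are not near have total weight $O(\delta_n)$;

(ii) its mixing distribution tends weakly, uniformly over such $g$, to the limit of the true mixing distribution.

Property (ii) follows from (i), $\|g-g_0\|_1\lesssim\delta_n$, compactness of $U_{m+2}$ and identifiability of finite normal mixtures.

For $m\ge m_0$, repeating a component of $g_0$ shows that $V_m\ge-O_p(1)$. Hence (i) and (ii) apply to almost maximizers. Below, $h_0$ refers to the decomposition of $h_g$ itself, so that $|h_0|\lesssim\delta_ng_0^{-1/8}$.

PROOF OF THEOREMS 1 AND 2. Let $m=m_0+k$, and let $g$ be an almost maximizer of order $m$. We begin with unequal variances, and do not yet assume that the true components are distinct.

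The remote components of $g$ have coefficients $a_j\lesssim\lambda$ in (A.9). Indeed, $\int u_j$ increases with $a_j$. At $a_j=C\lambda$ we have $h_j\le1$ on $\mathcal X$, so $\int u_j\gtrsim C^2\delta_n^2$. For large $C$ this contradicts Lemma 2(a).

Remove any set of remote components, and write $g=g'+Hg_0$ and $h'=h_{g'}$. Then $h'\ge h_0$, and $h_0\to0$ uniformly on $\mathcal X$. Hence, on $\mathcal X$,

$$
\log\frac{1+h'+H}{(1+h')(1+H)}=\log\Bigl\{1-\frac{h'H}{(1+h')(1+H)}\Bigr\}\le2|h_0|H.
$$

If $h'=h_0$, the same bound holds for the absolute value. By (A.10),

$$
V(g)\le V(g')+\Lambda(H)+\sum_{\text{removed}}p_n(\sigma_j)+o_p(1), \tag{A.14}
$$

with equality up to $o_p(1)$ when $h'=h_0$.

Applying Lemma 4 to the mixtures $g_0+Hg_0$ gives

$$
2V_m\ge T_k-O_p(1)=2k\lambda+o_p(\lambda).
$$

Suppose $g$ has exactly $d$ remote components, and remove all of them. Then (A.14) and Lemmas 3(b), 4 and 5 give $2V_m\le2d\lambda+o_p(\lambda)$. Thus $d\ge k$ w.h.p.

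Now remove exactly $k$ remote components. The remaining mixture $g'$ has $m_0$ components, so

$$
2V_m\le2V(g')+T_k+o_p(1)\le2V_{m_0}+T_k+o_p(1). \tag{A.15}
$$

Suppose next that the limiting true components are distinct, and let $g'$ be an almost maximizer of order $m_0$. By (ii), all its components are near, so $h'=h_0$. Add $k$ remote components that nearly attain $T_k$. The equality case of (A.14) and Lemma 4 give the reverse of (A.15). Hence

$$
LR_n(m_0,m_0+k)=T_k+o_p(1).
$$

The same $W$ serves for every $k$, so Lemma 5 proves Theorem 2.

For a common variance, the proof that $d\ge k$ is unchanged. For the remaining steps we must check that the fitted $\sigma$ is close enough to one. Consider

$$
\Bigl\|\sum_j\alpha_jf(\cdot;\theta_j,\sigma)-\sum_rw_rf(\cdot;\theta_{0r},1)\Bigr\|_2^2,
$$

where the first sum is over near components. This is an analytic function of parameters in a compact semianalytic set, and by identifiability it vanishes only if $\sigma=1$.

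Łojasiewicz's inequality [Bierstone and Milman (1988), Theorem 6.4] therefore bounds $|\sigma-1|$ by a constant times a positive power of this function. At an almost maximizer of order $m_0$ or $m$, the function is $O(\delta_n^2)$. Remote components with the fitted variance thus have $s=1+O(\delta_n^c)$.

Replacing $s$ by $1$ changes $e_\omega$ negligibly in $L^2$. By integration by parts, it also changes $Z(\omega)$ negligibly. This gives (A.15). For the reverse inequality, add components with the fitted variance and $\Delta(z_j)\ge3R$, as Lemma 5 permits. Theorem 1 follows. $\square$

PROOF OF THEOREM 3. By (i), every fitted component of weight at least $n^{-1/4}$ is near. Since $\eta$ is arbitrary, this and (ii) give $\hat\sigma\to1$ in probability. The function $J$ is positive and continuous at $\kappa$, by C1–C3 and dominated convergence. Hence $\hat b_n-b_n=o_p(1)$.

Every sequence in $\mathcal N$ has a convergent subsequence. Along it, (A.15) and Lemma 5 bound the upper limit of the rejection probability by $\beta$, because $\Xi_k$ has a continuous distribution. At a point of order $m_0$, the limit equals $\beta$ by Theorem 1 or 2.

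If the true order lies in $(m_0,m]$, apply the Appendix with that order. Then (ii) shows that $V_{m_0}\le-\lambda^2$ w.h.p. On the other hand, $V_m\ge-O_p(1)$ and $\hat b_n=O_p(\lambda)$. So the test rejects w.h.p. $\square$

PROOF OF THEOREM 4. W.h.p., the almost maximizer has at least $k$ remote components and, by (ii), at least $m_0$ near ones. There are therefore exactly $k$ and $m_0$. The remote weight is $PH=o_p(n^{-1/2})$ by Lemma 4.

Equality up to $o_p(1)$ in (A.15) gives $V(g')\ge V_{m_0}-o_p(1)$ for the near part $g'$. After normalization, $g'$ is a consistent estimator in the $m_0$-component model, and all consistent estimators have the same limiting penalty. So $g'$ maximizes $l_n$, to within $o_p(1)$, over a small fixed neighborhood of $\vartheta_0$.

On this neighborhood the log-density is smooth, with derivatives bounded by polynomials in $x$. The information $\mathcal I$ is nonsingular by the linear independence used in Lemma 1. The standard theorem for approximate M-estimators [van der Vaart (1998), Theorem 5.23] gives the normal limit. $\square$

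PROOF OF COROLLARY 1. For $m<m_0$, (ii) gives $V_m\le-\lambda^2$ w.h.p. Since $c_n=O(\lambda)$, these orders are not selected. By (2.1), the successive increments of the criterion beyond $m_0$ converge jointly to $\xi_j-x$. These decrease in $j$, and the number of positive ones is Poisson with mean $e^{-x/2}$. $\square$
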